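\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\oo}{\overline}

\begin{document}

\title{The range of the deleted product criterion \\
for almost $r$-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Mabillard and Wagner proved that, when $rd \geq (r+1)k+3$, the
deleted product of a $k$-complex determines whether the complex has an
almost $r$-embedding in $\RR^d$. They asked whether the restriction on
the dimensions is needed. We shall show that, for every $r \geq 3$, it
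cannot be dropped, and that the critical value of $d/k$ is $q/(q-1)$,
where $q$ is the least prime power greater than $r$. For each larger
ratio, the criterion is correct up to a bounded error in $d$. For each
smaller ratio greater than $1$, it can be wrong by an amount proportional
to $k$. The counterexamples are products of punctured lens spaces and
intervals.

\smallskip
\noindent 2020 {\it Mathematics Subject Classification.}
Primary: 57Q35; Secondary: 55R80, 55S91, 52A35.

\smallskip
\noindent {\it Keywords:} Almost $r$-embedding, deleted product,
metastable range, removal of singularities, lens space.
\end{abstract}

\section{Introduction}

A continuous map from a finite simplicial complex $K$ to $\RR^d$ is
called an {\bf almost $r$-embedding} provided the images of any $r$
pairwise disjoint simplices have no common point. Such a map gives rise
to an equivariant map from the $r$-fold deleted product of $K$ to a
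sphere of dimension $(r-1)d-1$. The {\bf deleted product criterion} is
the converse assertion. Writing $k = \dim K$, Weber \cite{Web} proved it
for $r = 2$ and $2d \geq 3k+3$. Mabillard--Wagner \cite{MW} extended it
to all $r$ in the {\bf $r$-metastable range} $rd \geq (r+1)k+3$; see also
Skopenkov \cite{Sko}.

For embeddings, the criterion is known to fail outside the metastable
range, by work including that of Segal--Spie\.z \cite{SS},
Freedman--Krushkal--Teichner \cite{FKT} and Segal--Skopenkov--Spie\.z
\cite{SSS}. The first of the open problems listed in \cite{MW} asks
whether the restriction is needed for general $r$. If $r$ is not a prime
power then, by Avvakumov--Karasev--Skopenkov \cite{AKS}, the equivariant
map exists whenever $d \geq 2$, so counterexamples can be read off from
the generalized van Kampen--Flores theorem \cite{Sar}, \cite{Vol}. For
prime powers $r \geq 3$, where the equivariant condition is a genuine
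constraint, we know of no earlier counterexample in large codimension.

Throughout, $q$ denotes the least prime power strictly greater than $r$.
Our two main results locate the boundary at $d/k = q/(q-1)$. Theorem
\ref{2.4} gives, for every $r \geq 3$ and all large $k$, a $k$-manifold
which satisfies the equivariant condition already for $d = k$, yet has
no almost $r$-embedding in dimensions below $qk/(q-1) - O(\log k)$. This
answers the question: a restriction is needed for every $r$ and, when
$r+1$ is a prime power, the metastable inequality is best possible up to
an additive constant. Theorem \ref{2.3} shows that, when $d/k$ stays
above $q/(q-1)$ by a fixed margin, the equivariant condition yields an
almost $r$-embedding in $\RR^{d+O(1)}$. For instance, the critical ratio
for $r = 3$ is the metastable ratio $4/3$, whereas for $r = 5$ it is
$7/6$ rather than $6/5$. When $r+1$ is not a prime power, we have not
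decided whether the bounded error can be removed.

The proof of Theorem \ref{2.3}, in Section 3, adapts the removal of
singularities technique of Gromov--Eliashberg \cite[Section 2.1]{Gro},
\cite{Szu}. The obstacle to that technique is that the $r$-tuples to be
removed may overlap. We shall separate them by means of the equivariant
maps of \cite{AKS}, which strengthen a theorem of \"Ozaydin \cite{Oza}.
The proof of Theorem \ref{2.4}, in Section 4, plays the prime dividing
$q$ against the primes dividing $r$. The idea that the deleted product
obstruction overlooks torsion at other primes goes back, for $r=2$, to
Rees \cite{Ree}. The detection of local multiple points by characteristic
classes was developed, for primes and for powers of $2$, by Karasev
\cite{Kar} and Blagojevi\'c--Karasev \cite{BK}.

\section{Statement of the two theorems}

We shall fix some notation, quote two known results, then state our
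theorems and combine them in a corollary.

All maps are continuous. For $s \geq 2$, let $W_s^d$ be the space of
$s$-tuples of vectors in $\RR^d$ with sum zero, let $W_s = W_s^1$ and let
$S(W_s^d)$ be the unit sphere. The {\bf deleted product} $D_s(K)$ is the
union of the products $\sigma_1 \times \dots \times \sigma_s$ of pairwise
disjoint closed simplices of $K$. The symmetric group $\Sigma_s$ acts on
these spaces, and it acts freely on $D_s(K)$. Given
$f : K \rightarrow \RR^d$, we define an equivariant map
$$\oo{f} \: : \: D_r(K) \rightarrow W_r^d$$
by sending $(y_1, \dots, y_r)$ to the tuple $(f(y_1), \dots, f(y_r))$
with its mean subtracted. Thus, $f$ is an almost $r$-embedding if and
only if $\oo{f}$ has no zeros.

Let $\emb_r(K)$ be the least $d$ such that $K$ has an almost
$r$-embedding in $\RR^d$. Let $\ind_r(K)$ be the least $d$ such that
there is an equivariant map $D_r(K) \rightarrow S(W_r^d)$. Then
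$$\ind_r(K) \leq \emb_r(K) \leq 2 \dim K + 1 \; .$$
The next result is quoted only for comparison.

\begin{thm} \label{2.1}
{\rm (See \cite[Theorem 2]{MW}, \cite{Sko}.)} If $\dim K = k$ and
$rd \geq (r+1)k+3$ and $\ind_r(K) \leq d$, then $\emb_r(K) \leq d$.
\end{thm}

\begin{thm} \label{2.2}
{\rm (See \cite[Theorem 2.2 and the proof of Lemma 3.2]{AKS}.)} Let
$s \geq 2$.

\noindent {\bf (1)} If $s$ is not a prime power, then every finite
complex with a free action of $\Sigma_s$ has an equivariant map to
$S(W_s^2)$.

\noindent {\bf (2)} Every integer congruent to $1$ modulo
$\gcd \{ \binom{s}{i} : 0 < i < s \}$ is the degree of an equivariant
self-map of $S(W_s^2)$.
\end{thm}

\begin{thm} \label{2.3}
Let $r \geq 2$. Let $K$ be a finite $k$-dimensional complex with
$\ind_r(K) \leq d$. Let $e$ be a positive integer such that
$(q-1)(d-e) > qk$. Then
$$\emb_r(K) \leq d + 2(q-r-1) \lceil d/e \rceil \; .$$
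\end{thm}

\begin{thm} \label{2.4}
Let $r \geq 3$. There is a constant $c$ such that, for every sufficiently
large $k$, some triangulated compact $k$-manifold with boundary $K$
satisfies
$$\ind_r(K) \leq k \; , \qquad
  \emb_r(K) \geq \frac{q}{q-1} \, k - c \log k \; .$$
For infinitely many $k$, the second inequality can be replaced by
$\emb_r(K) \geq q(k-2)/(q-1)$.
\end{thm}

In particular, the criterion fails for every large $k$ and every $d$ such
that $k \leq d < qk/(q-1) - c \log k$. When $q = r+1$, it fails for
infinitely many pairs $(k, d)$ such that $(k, d+5)$ is in the
$r$-metastable range.

\begin{cor} \label{2.5}
Let $r \geq 3$ and let $\theta$ be a real number. Consider the assertion
that, for some constant $c$, every finite complex $K$ satisfies
$$\emb_r(K) \leq \max \{ \ind_r(K), \, \theta \dim K \} + c \; .$$
The assertion is true when $\theta > q/(q-1)$ and false when
$\theta < q/(q-1)$.
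\end{cor}

\begin{proof}
The second part is immediate from Theorem \ref{2.4}. For the first part,
let $k = \dim K$ and put
$d = \max \{ \ind_r(K), \lceil \theta k \rceil \}$ and
$e = d - \lfloor qk/(q-1) \rfloor - 1$. For large $k$, the integer $e$ is
positive and $d/e$ is bounded, so Theorem \ref{2.3} applies. For the
remaining $k$, we use the bound $\emb_r(K) \leq 2k+1$.
\end{proof}

\section{Proof of the embedding theorem}

We shall prove Theorem \ref{2.3} by starting with an equivariant map
without zeros and replacing its coordinates, $e$ at a time, by
coordinates having the form $\oo{g}$. We regard $K$ as a polyhedron in
some Euclidean space. Points are said to be {\bf $\eta$-separated} when
their mutual distances are at least $\eta$. An equivalence relation on
$K$ is said to be {\bf closed} when it is closed in $K \times K$.

\begin{lem} \label{3.1}
Let $T$ be a compact $\Sigma_s$-invariant set of $s$-tuples of distinct
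points of $K$. Let $\phi : T \rightarrow S(W_s^e)$ be equivariant. Then
there exists $\eta > 0$ with the following property. Given a closed
equivalence relation on $K$ such that no class contains $s+1$ points that
are $\eta$-separated, there is a map $g : K \rightarrow \RR^e$ which is
non-constant on every tuple in $T$ whose entries are all equivalent.
\end{lem}

\begin{proof}
Write $\phi = (\phi_1, \dots, \phi_s)$. Choose $\eta$ such that the
entries of each tuple in $T$ are $2\eta$-separated and such that
$|\phi(y) - \phi(y')| < 1/\sqrt{s}$ whenever $y, y' \in T$ and
$|y_i - y'_i| < \eta$ for all $i$. Given the relation, let $T'$ be the
compact set of tuples in $T$ whose entries are equivalent.

Suppose that $y, y' \in T'$ and $y_1 = y'_1$. The entries of $y$ and $y'$
all lie in one class. So each entry of $y'$ is at distance less than
$\eta$ from an entry of $y$. Two entries of $y'$ cannot be that close to
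the same entry of $y$. Hence, after permuting $y_2, \dots, y_s$, which
does not alter $\phi_1(y)$, we have $|y_i - y'_i| < \eta$ for all $i$.
Therefore $|\phi_1(y) - \phi_1(y')| < 1/\sqrt{s}$.

It follows that, for each $x \in K$, there exists $v_x \in \RR^e$ such
that $|\phi_1(y) - v_x| < 1/\sqrt{s}$ for all $y \in T'$ with $y_1 = x$.
By the compactness of $T'$, the inequality persists for $y_1$ in some
neighbourhood of $x$. Combining the vectors $v_x$ by a partition of
unity, we obtain a map $g$ such that $|\phi_1(y) - g(y_1)| < 1/\sqrt{s}$
for all $y \in T'$. By equivariance, the same holds for every index. So
$(g(y_1), \dots, g(y_s))$ is at distance less than $1$ from $\phi(y)$.
But $\phi(y)$ is at distance at least $1$ from every constant tuple.
\end{proof}

\begin{lem} \label{3.2}
Consider a closed equivalence relation on $K$ whose classes have fewer
than $q$ points. Let $r < s \leq q$ and $\eta > 0$. Then there is a map
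$g : K \rightarrow \RR^{2(q-s)}$ which is non-constant on every set of
$s$ equivalent $\eta$-separated points.
\end{lem}

\begin{proof}
We argue by downward induction on $s$, for all $\eta$ at once. The case
$s = q$ is vacuous. Suppose that $r < s < q$. Then $s$ is not a prime
power. The set $T$ of $\eta$-separated $s$-tuples is compact, and it is
contained in the deleted product of a fine subdivision of $K$. By part
(1) of Theorem \ref{2.2}, there is an equivariant map
$T \rightarrow S(W_s^2)$. Let $\eta'$ be the number supplied by Lemma
\ref{3.1}. Let $g' : K \rightarrow \RR^{2(q-s-1)}$ be the map supplied by
the inductive hypothesis for $s+1$ and $\eta'$. Refine the given relation
by requiring, in addition, equal values of $g'$. The refined relation is
closed and satisfies the condition in Lemma \ref{3.1}. That lemma yields
a map $g'' : K \rightarrow \RR^2$, and we put $g = (g', g'')$.
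\end{proof}

\begin{pro} \label{3.3}
Suppose that $(q-1)j > qk$, where $k = \dim K$. Let
$$(\Theta, \Psi) \: : \: D_r(K) \rightarrow W_r^j \oplus W_r^e$$
be an equivariant map without zeros such that $\Theta$ is polynomial.
Then there are maps $f : K \rightarrow \RR^j$ and
$g : K \rightarrow \RR^{e + 2(q-r-1)}$ such that
$(\Theta + \oo{f}, \, \oo{g})$ has no zeros.
\end{pro}

\begin{proof}
Let $\mathcal{P}$ be the space of polynomial maps, with degree at most
$q+r$, from the ambient space of $K$ to $\RR^j$. For $f \in \mathcal{P}$,
let $Z_f$ be the zero set of $\Theta + \oo{f}$. Let $\sim_f$ be the
finest equivalence relation on $K$ such that the entries of each tuple in
$Z_f$ are equivalent. We claim that, for a dense set of $f$, every class
has fewer than $q$ points.

Suppose that some class has at least $q$ points. Starting with one tuple
in that class and successively adjoining tuples that meet the previous
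ones, we find distinct points $x_1, \dots, x_t$, with $q \leq t < q+r$,
together with a connected hypergraph on $\{1, \dots, t\}$ whose edges
index tuples in $Z_f$. Fix $t$, the hypergraph and the points. The
condition that a tuple $y$ belongs to $Z_f$ prescribes the differences
between the vectors $f(y_i)$. By connectedness, all the differences
$f(x_i) - f(x_1)$ are prescribed. Evaluation at $t$ distinct points is a
surjection $\mathcal{P} \rightarrow (\RR^j)^t$, so $f$ is confined to an
affine subspace with codimension $(t-1)j$. Now let the points vary. The
possible $(f, x_1, \dots, x_t)$ form a semialgebraic set with dimension
at most
$$\dim \mathcal{P} - (t-1)j + tk < \dim \mathcal{P} \; ,$$
the inequality holding because $(t-1)/t \geq (q-1)/q > k/j$. The
projection of that set to $\mathcal{P}$ is nowhere dense. There are only
finitely many hypergraphs to consider, so the claim is established.

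Choose such an $f$, small enough that $(\Theta + \oo{f}, \Psi)$ has no
zeros. The relation $\sim_f$ is closed, since it is the $q$-fold
composite of the compact relation of being equal or being entries of a
common tuple in $Z_f$. Apply Lemma \ref{3.1} with $s = r$ and $T = Z_f$
and $\phi = \Psi / |\Psi|$, obtaining a number $\eta$. Apply Lemma
\ref{3.2} with $s = r+1$ and that $\eta$, obtaining
$g' : K \rightarrow \RR^{2(q-r-1)}$. Refining $\sim_f$ by the values of
$g'$, Lemma \ref{3.1} yields $g'' : K \rightarr\RR^e$ which is
non-constant on each tuple in $Z_f$ where $g'$ is constant. Putting
$g = (g', g'')$, then $\oo{g}$ has no zeros on $Z_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2.3}]
Consider an equivariant map without zeros
$$(\oo{F}, \Phi) \: : \: D_r(K) \rightarrow W_r^a \oplus W_r^b$$
where $F : K \rightarrow \RR^a$ and $a + b \geq d$. By hypothesis, one
exists with $a = 0$ and $b = d$. Having no zeros is an open condition.
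So, by approximation and averaging over $\Sigma_r$, we may assume that
$F$ and $\Phi$ are polynomial. If $b > 0$, let $e' = \min \{ b, e \}$ and
write $\Phi = (\Phi', \Psi)$ where $\Psi$ takes values in $W_r^{e'}$.
Since $a + b - e' \geq d - e$, Proposition \ref{3.3} applies with
$\Theta = (\oo{F}, \Phi')$. Adding $\oo{f}$ to $\Theta$ preserves the
form of the first $a$ coordinates. So we obtain a map of the same kind
as before, with $(a, b)$ replaced by
$$(a + e' + 2(q-r-1), \; b - e') \; .$$
After $\lceil d/e \rceil$ steps, we have $b = 0$ and
$a = d + 2(q-r-1) \lceil d/e \rceil$. Then $F$ is an almost
$r$-embedding.
\end{proof}

\section{Products of lens spaces}

In this section, we shall prove Theorem \ref{2.4}. Let $r \geq 3$ and
write $q = \ell^a$ with $\ell$ prime. By Bertrand's postulate,
$r < q < 2r$. So $r$ is not a power of $\ell$. The greatest common
divisor of the binomial coefficients $\binom{r}{i}$, for $0 < i < r$, is
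$p$ when $r$ is a power of a prime $p$, and otherwise it is $1$. In
either case, it is coprime to $\ell$. We write $\Conf_s(M)$ for the
space of $s$-tuples of distinct points of a space $M$.

\begin{pro} \label{4.1}
Let $M$ be a compact orientable piecewise linear manifold, with dimension
$k \geq 3$, having the $\ZZ[1/\ell]$-homology of a point. Then there is
an equivariant map $\Conf_r(M) \rightarrow S(W_r^k)$.
\end{pro}

\begin{proof}
Let $R = \ZZ[1/\ell]$. The space $\Conf_r(M)$ is homotopy equivalent to
the configuration space of the interior of $M$. After removing $j$ points
from the interior, the reduced $R$-homology is concentrated in degree
$k-1$ and has a basis given by small spheres about those points. Since
$M$ is orientable, the monodromy of each Fadell--Neuwirth fibration fixes
that basis. By the Serre spectral sequence, $H_i(\Conf_r(M); R) = 0$ for
$i > i_0$, where $i_0 = (r-1)(k-1)$.

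Replace $\Conf_r(M)$ by an equivariant deformation retract $X$ which is a
finite free $\Sigma_r$-complex with dimension at most $rk$. Let $C_i$ be
the module of $i$-chains of $X$ over $R$ and let $B_i \subseteq C_i$ be
the submodule of boundaries. For $i > i_0$, the sequence
$$0 \rightarrow B_i \rightarrow C_i \rightarrow B_{i-1} \rightarrow 0$$
is exact and $R$-split. Projective $R\Sigma_r$-modules are injective
relative to $R$-split monomorphisms. So, by downward induction, these
sequences split over $R\Sigma_r$. Hence, for any $\ZZ\Sigma_r$-module $A$
and any $i \geq i_0 + 2$, each element of $H^i_{\Sigma_r}(X; A)$ is
annihilated by a power of $\ell$.

Let $S = S(W_r^k)$, a sphere with dimension $s = (r-1)k - 1$. By part (2)
of Theorem \ref{2.2}, and by joining with an identity map, $S$ has an
equivariant self-map $\psi$ whose degree is divisible by $\ell$. We have
$rk - 1 \leq 2s - 2$. So, for $i < rk$, every element of $\pi_i(S)$ is a
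suspension, and $\psi$ acts on $\pi_i(S)$ as multiplication by its
degree.

We now use $\psi$ to annihilate obstructions, much as self-maps of degree
zero are used in \cite{AKS}. There is an equivariant map from the
$s$-skeleton of $X$ to $S$. Given an equivariant map on the $i$-skeleton,
where $s \leq i < rk$, the obstruction class lies in
$H^{i+1}_{\Sigma_r}(X; \pi_i(S))$. Since $i + 1 \geq (r-1)k \geq i_0+2$,
that class becomes zero when we compose the map with a power of $\psi$.
After an alteration on the $i$-cells, the composite extends over the
$(i+1)$-skeleton. Induction completes the proof.
\end{proof}

Let $h = h_1 + \dots + h_m$, where each $h_i$ is a power of $\ell$,
possibly $1$. Put
$$n_i = (q-1)h_i + 1 \; , \qquad n = n_1 + \dots + n_m \; , \qquad
  d = 2qh - 1 \; .$$
Let $C$ be the group of complex $\ell$-th roots of unity. Let $L_i$ be
the lens space $S^{2n_i - 1}/C$ with an open ball removed. We define
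$$M = \prod_{i=1}^m \big( L_i \times [0, 1] \big) \; .$$
This manifold satisfies the hypothesis of Proposition \ref{4.1}, and its
dimension is $2n = 2(q-1)h + 2m$. We shall show that every map
$M \rightarrow \RR^d$ has a $q$-fold point.

From now on, cohomology has coefficients in $\FF_\ell$, the Euler class
is written as $\eu$, and $\doteq$ denotes equality up to a non-zero
scalar. Note that real representations of $\ell$-groups give rise to
$\FF_\ell$-orientable bundles. Let $B$ be the interior of $M$. Let
$\lambda_i$ be the standard complex line bundle pulled back from $L_i$,
and let $x_i = \eu(\lambda_i) \in H^2(B)$. The tangent bundle of $B$ is
$V = \bigoplus_i \lambda_i^{\oplus n_i}$. A monomial $\prod_i x_i^{j_i}$
is non-zero precisely when $j_i < n_i$ for all $i$.

We need two standard constructions. Let $Y \rightarrow Y'$ be a fibre
bundle whose fibre $F$ has the homotopy type of a finite complex with
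dimension $\nu$. Let $\zeta \in H_\nu(F)$ be fixed by the monodromy. The
edge map of the Serre spectral sequence, followed by evaluation on
$\zeta$, gives the {\bf integration along $\zeta$}
$$\textstyle \int \: : \: H^{i+\nu}(Y) \rightarrow H^i(Y') \; .$$
It commutes with pullbacks, it is $H^*(Y')$-linear up to sign, it
vanishes in degrees below $\nu$, and in degree $\nu$ it is evaluation on
$\zeta$. Secondly, given an $\ell$-subgroup $\Gamma \leq \Sigma_N$, we
write $\Pi Y = E\Gamma \times_\Gamma Y^N$. A class $\alpha \in H^i(Y)$
has a Steenrod {\bf external power} $P(\alpha) \in H^{Ni}(\Pi Y)$. The
external power of a Thom class is a Thom class, so
$P(\eu(U)) \doteq \eu(\Pi U)$ for an $\FF_\ell$-oriented vector bundle
$U$.

\begin{lem} \label{4.2}
With the notation above, integration along $\zeta^{\times N}$ in the
bundle $\Pi Y \rightarrow \Pi Y'$ satisfies
$\int P(\alpha) \doteq P(\int \alpha)$.
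\end{lem}

\begin{proof}
Up to homotopy, $Y$ has a cell structure, filtered by the skeleta of
$Y'$, with one cell for each pair consisting of a cell of $Y'$ and a
cell of $F$. A cell with dimension $i+\nu$ and filtration at most $i$
must come from an $i$-cell and a $\nu$-cell. Thus the top row of the
$E^1$-page is a subcomplex of the cellular chain complex $C_*(Y)$. The
rule $\sigma \mapsto \sigma \otimes \zeta$ therefore defines, up to sign,
a chain map $\kappa : C_*(Y') \rightarrow C_{*+\nu}(Y)$, and $\int$ is
induced by the transpose of $\kappa$. The chain complex of $\Pi Y$ is
$C_*(E\Gamma) \otimes_\Gamma C_*(Y)^{\otimes N}$, and the corresponding
chain map for $\Pi Y$ is $1 \otimes \kappa^{\otimes N}$. No twisting
occurs, because the sign representation of $\Gamma$ over $\FF_\ell$ is
trivial. Finally, $P(\alpha)$ is represented by the tensor product of the
augmentation of $C_*(E\Gamma)$ with the $N$-th tensor power of a cocycle
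representing $\alpha$.
\end{proof}

Let $E_1 \rightarrow B$ be the bundle of ordered configurations of $\ell$
points in the fibres of $V$. Let $C$ permute the points cyclically, and
put $Y_1 = E_1/C$. The fibre of $Y_1$ is
$F = \Conf_\ell(\RR^{2n})/C$. It has the homotopy type of a finite
complex with dimension $\nu = (2n-1)(\ell-1)$; see \cite{BZ}. By a
theorem of Cohen, the map $H^*(BC) \rightarrow H^*(F)$ is injective in
degrees at most $\nu$; see \cite[Theorem 6.1]{BLZ}.

Let $t \in H^2(Y_1)$ be the Euler class of the standard complex
representation of $C$. Put $u = t^{\ell-1}$ and $\epsilon = \eu(W_\ell)$.
Then $\epsilon^2 \doteq u$. By Cohen's theorem, there exists
$\zeta \in H_\nu(F)$ on which $\epsilon u^{n-1}$ takes the value $1$. The
monodromy fixes $\zeta$, because the structure group $U(n)$ is connected.
For $0 \leq b \leq a$, we define a vector bundle on $B$ by
$$U_b = \bigoplus_{i=1}^m
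  \lambda_i^{\oplus (\ell^b - 1)(h_i - 1)} \; .$$

\begin{lem} \label{4.3}
For $0 \leq b < a$, let
$\alpha_b = \eu \big( W_\ell^d \oplus (U_b \otimes \RR^\ell) \big)
\in H^*(Y_1)$, where $\RR^\ell$ is the regular representation of $C$.
Integrating along $\zeta$, we have $\int \alpha_b \doteq \eu(U_{b+1})$.
\end{lem}

\begin{proof}
Write $z_i = x_i^{\ell-1}$. We have
$$\eu(\lambda_i \otimes W_\ell) = \prod_{j=1}^{\ell-1} (x_i + jt)
  = z_i - u \; .$$
Subtracting from each configuration its mean, we obtain a section of
$V \otimes W_\ell$ without zeros. Therefore
$\prod_i (u - z_i)^{n_i} = 0$. Also, $\int \epsilon u^j$ is $0$ for
$j < n-1$ and is $1$ for $j = n-1$. So, given a polynomial $Q(u)$ whose
coefficients are polynomials in the $x_i$, then $\int \epsilon Q(u)$ is
the coefficient of $u^{n-1}$ in the remainder of $Q(u)$ modulo
$\prod_i (u - z_i)^{n_i}$. Equivalently, it is the coefficient of
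$u^{-1}$ in the formal expansion of $Q(u) \prod_i (u - z_i)^{-n_i}$ in
descending powers of $u$.

Put $j_i = (\ell^b - 1)(h_i - 1)$ and $w_i = n_i - j_i > 0$. Since
$$\alpha_b \doteq \epsilon u^{qh-1}
  \prod_i x_i^{j_i} (u - z_i)^{j_i} \; ,$$
we obtain
$$\int \alpha_b \doteq \sum_{v_1, \dots, v_m} \; \prod_i
  \binom{w_i - 1 + v_i}{v_i} x_i^{j_i + (\ell-1)v_i}$$
summed over the non-negative integers $v_i$ such that
$\sum_i v_i = \sum_i (qh_i - w_i)$.

Consider a term such that $v_i > qh_i - w_i$ for some $i$. If
$v_i \geq qh_i$, then $v_i \geq n_i$, so the power of $x_i$ vanishes.
Otherwise, $w_i - 1$ and $v_i$ are both less than the $\ell$-power
$qh_i$, while their sum is at least $qh_i$. Their addition in base $\ell$
involves a carry so, by Kummer's theorem, the binomial coefficient
vanishes. The only remaining term has
$v_i = qh_i - w_i = \ell^b(h_i - 1)$ for all $i$. Its binomial
coefficients $\binom{qh_i - 1}{v_i}$ are non-zero modulo $\ell$, and
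$j_i + (\ell-1)v_i = (\ell^{b+1} - 1)(h_i - 1)$.
\end{proof}

\begin{pro} \label{4.4}
Fix a metric on $M$. There exists $\eta > 0$ such that every map
$f : M \rightarrow \RR^{2qh-1}$ is constant on some set of $q$ points
that are $\eta$-separated.
\end{pro}

\begin{proof}
Let $E_0 = B$ and $\Gamma_0 = 1$. Recursively, let $E_{b+1}$ be the fibre
product, over $B$, of $E_b$ and $\ell^b$ copies of $E_1$. The wreath
product
$$\Gamma_{b+1} = C^{\ell^b} \rtimes \Gamma_b \leq \Sigma_{\ell^{b+1}}$$
acts freely on $E_{b+1}$. Put $Y_b = E_b / \Gamma_b$. Taking
$\Gamma = \Gamma_b$ and $N = \ell^b$, the bundle
$Y_{b+1} \rightarrow Y_b$ is the pullback of $\Pi Y_1 \rightarrow \Pi B$
along the map $Y_b \rightarrow \Pi B$ given by a classifying map and the
diagonal of $B^N$.

For $0 \leq b \leq a$, we define
$$\theta_b = \eu \big( W_{\ell^b}^d \oplus
  (U_{a-b} \otimes \RR^{\ell^b}) \big) \in H^*(Y_b)$$
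with the understanding that $W_1^d = 0$. As a representation of
$\Gamma_{b+1}$, the space $W_{\ell^{b+1}}$ is the direct sum of
$W_{\ell^b}$ and $\ell^b$ copies of $W_\ell$ permuted by $\Gamma_b$.
Suppressing pullbacks, we deduce that
$$\theta_{b+1} \doteq \eu(W_{\ell^b}^d) \, P(\alpha_{a-b-1}) \; .$$
By Lemmas \ref{4.2} and \ref{4.3}, integration from $Y_{b+1}$ to $Y_b$
gives
$$\int \theta_{b+1} \doteq \eu(W_{\ell^b}^d) \, P(\eu(U_{a-b}))
  \doteq \theta_b \; .$$
Now $\theta_0 \doteq \prod_i x_i^{(q-1)(h_i - 1)} \neq 0$. Therefore
$\theta_a = \eu(W_q^d)$ is non-zero on $Y_a$.

There is a $\Gamma_b$-equivariant map from $E_b$ to the bundle of
configurations of $\ell^b$ points in the fibres of $V$. Indeed, having
constructed the configuration $(\xi_i)$ for a point of $E_b$, and given
$\ell^b$ further configurations $(\xi_{i,1}, \dots, \xi_{i,\ell})$, we
form the configuration $(\xi_i + \delta \xi_{i,j})$ where
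$$\delta = \frac{\min_{i \neq i'} |\xi_i - \xi_{i'}|}
  {3 \max_{i,j} |\xi_{i,j}|} \; .$$
A rescaled exponential map $V \rightarrow B$ is injective on each fibre.
So we obtain a $\Gamma_a$-equivariant map $E_a \rightarrow \Conf_q(M)$.
It follows that $\eu(W_q^d)$ is non-zero on $\Conf_q(M)/\Gamma_a$. The
coefficients being in a field, that class is non-zero on some compact
subspace $A$. Choose $\eta$ such that the configurations in $A$ are
$\eta$-separated. Evaluating $f$ on configurations and subtracting the
mean, we obtain a section of $W_q^d$. That section must vanish somewhere
on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{2.4}]
Suppose that $k \geq 2(q-1)h + 2m$. Let $K$ be a triangulation of the
product of $M$ with a cube, the cube being chosen so that $\dim K = k$.
Since $D_r(K) \subseteq \Conf_r(K)$, Proposition \ref{4.1} gives
$\ind_r(K) \leq k$. Take the mesh of $K$ to be less than $\eta/2$, with
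$\eta$ as in Proposition \ref{4.4}. Then $\eta$-separated points lie in
pairwise disjoint simplices. Restricting maps to a copy of $M$ in $K$,
and recalling that $q > r$, we deduce that
$$\emb_r(K) \geq 2qh \; .$$

Taking $m = 1$, with $h$ a power of $\ell$ and $k = 2(q-1)h + 2$, we
obtain the last assertion of the theorem. For arbitrary large $k$, let
$h$ be the greatest integer such that
$$2(q-1)h + 2\ell(1 + \log_\ell k) \leq k \; .$$
Using the expansion of $h$ in base $\ell$, we can write $h$ as a sum of
$m$ powers of $\ell$ with $m \leq \ell(1 + \log_\ell k)$. The above
construction applies, and $2qh = qk/(q-1) - O(\log k)$.
\end{proof}

\end{document}
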